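\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\wedge}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\G}{\mathrm G_2}
\newcommand{\SU}[1]{\mathrm{SU}(#1)}
\newcommand{\OO}{\mathcal O}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nn}[1]{\|#1\|_{\bullet}}

\begin{document}

\title{Infinitely many nearly K\"ahler structures \\ on the six-sphere}
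\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $S^6$ carries infinitely many pairwise non-homothetic strict nearly K\"ahler structures. Two were known: the round one and the one found by Foscolo--Haskins. With the scalar curvature normalized to $30$, the volumes of the new metrics tend to zero, and they collapse to a $5$-dimensional orbifold. They are obtained by gluing a sphere of Taub--NUT spaces and a torus of Atiyah--Hitchin spaces into a quotient of a circle bundle with short fibres. The main tool is a perturbation theorem which reduces the existence of a nearly K\"ahler structure to a statement about the spectrum of the Hodge Laplacian.
\end{abstract}

\tableofcontents

%%%%%%%%%%%%
\section{Introduction} \label{sec:intro}
%%%%%%%%%%%%

Strict nearly K\"ahler $6$-manifolds are the links of $\G$ cones~\cite{Bar}, and they form one of the classes of building blocks in Nagy's structure theorem~\cite{Nagy}. They are Einstein with positive scalar curvature. Their Hodge theory was developed by Verbitsky~\cite{Verbitsky}, and was extended to all dimensions by Albanese--Karigiannis--Mart\'in-Merch\'an--Milivojevi\'c~\cite{AKMM}. As is stressed in~\cite{AKMM}, examples are scarce.

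The oldest example is the round $S^6$ with its octonionic almost complex structure. Butruille~\cite{Butruille} showed that there are exactly four simply connected homogeneous examples. Foscolo--Haskins~\cite{FH} found the first inhomogeneous ones, one on $S^6$ and one on $S^3\times S^3$, and conjectured that there are no others of cohomogeneity one. To our knowledge, no third nearly K\"ahler metric on $S^6$ has appeared in the literature. In contrast, B\"ohm~\cite{Bohm} constructed an infinite, non-collapsing sequence of Einstein metrics on $S^6$.

Our main result, Theorem~\ref{thm:main}, is that \emph{$S^6$ admits infinitely many nearly K\"ahler structures}. For every large integer $N$ we construct one with scalar curvature $30$ and volume asymptotic to a constant multiple of $1/N$. Thus finiteness and compactness both fail for nearly K\"ahler structures on $S^6$, and there are infinitely many cones with holonomy $\G$ that are homeomorphic to $\R^7$.

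We start from the homogeneous $S^3\times S^3$, viewed as a circle bundle over $X=S^2\times S^3$, and divide the length of its fibres by $N$. We then twist the bundle by a Dirac monopole that is singular along two spheres and a torus in $X$. Next we divide by an involution that exchanges the spheres and fixes the torus. The two remaining ends are filled in with families of gravitational instantons, and the resulting manifold turns out to be $S^6$.

This type of degeneration comes from physics, where the two kinds of bubbles are D6-branes and orientifold planes~\cite{Sen2}. Foscolo~\cite{Foscolo} realized it for hyperk\"ahler metrics on the K3 surface. Foscolo--Haskins--Nordstr\"om~\cite{FHN} constructed $\G$ metrics on collapsed circle bundles without singular fibres, and a formal picture with singular fibres over special Lagrangians is described by Li~\cite{Li}. Our analysis adapts Joyce's existence theorem~\cite{Joyce} to cones, and the use of families of hyperk\"ahler $4$-manifolds follows Joyce--Karigiannis~\cite{JK}.

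Here is an outline. Section~\ref{sec:prelim} collects the ingredients, and Section~\ref{sec:perturb} proves the perturbation theorem. We build approximate solutions in Section~\ref{sec:approx} and study their Hodge Laplacians in Section~\ref{sec:spectrum}. In Section~\ref{sec:sphere} we identify the manifold and deduce the main theorem. Section~\ref{sec:conclusion} contains comments and open questions.

%%%%%%%%%%%%
\section{Preliminaries} \label{sec:prelim}
%%%%%%%%%%%%

In this section we fix conventions for $\G$ cones and describe the spaces to be glued. Throughout, $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ are the $L^2$ norm and inner product, and $\Delta=dd^*+d^*d$. In sums over $i$, the triple $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.

\subsection{Nearly K\"ahler manifolds and their cones} \label{subsec:cones}

Let $M$ be a compact connected $6$-manifold with an $\SU3$ structure $(\omega,\Omega)$ and metric $g$. The cone $C(M)=\R_+\times M$ has a $\G$ structure with metric $dr^2+r^2g$, given by
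\begin{equation} \label{eq:cone}
\ph=r^2dr\w\omega+r^3\,\mathrm{Re}\,\Omega,\qquad \psi=*\ph=\tfrac12r^4\omega^2-r^3dr\w\mathrm{Im}\,\Omega .
\end{equation}
We call the structure \emph{nearly K\"ahler} if $d\ph=d\psi=0$, that is, if $d\omega=3\,\mathrm{Re}\,\Omega$ and $d\,\mathrm{Im}\,\Omega=-2\omega^2$. Then $(g,J)$ is strict nearly K\"ahler and $\Ric=5g$.

A form $\beta$ on $C(M)$ has \emph{weight} $m$ if $\mathcal L_{r\partial_r}\beta=m\beta$. Norms and integrals of such forms are computed along $\{r=1\}\cong M$. A closed form of weight $m\neq0$ has the primitive $\frac1m\iota_{r\partial_r}\beta$. If $\tau$ is a $6$-form of weight $0$, then $\int d\tau=0$ by Stokes' theorem.

We use the following facts from~\cite[Chapter 10]{Joyce} and~\cite{Bryant}. Let $\Theta$ be the map that sends a positive $3$-form to its Hodge dual in its own metric. Its derivative at $\ph$ has the form
\begin{equation} \label{eq:DTheta}
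D\Theta(\chi)=-*\chi+f(\chi)\,\psi+\alpha(\chi)\w\ph ,
\end{equation}
where $f\colon\Lambda^3\to\R$ and $\alpha\colon\Lambda^3\to\Lambda^1$ are $\G$-equivariant linear maps. If $\beta=\iota_Y\ph+\beta_{14}\in\Lambda^2_7\oplus\Lambda^2_{14}$, then
\begin{equation} \label{eq:2forms}
\beta\w\ph=2Y\w\psi-*\beta_{14},\qquad \beta\w\psi=3*Y .
\end{equation}
Finally, for every $\G$ structure $\tilde\ph$, with type projections $\tilde\pi$,
\begin{equation} \label{eq:bianchi}
d\tilde\ph=0\quad\Longrightarrow\quad\tilde\pi_7\,d\Theta(\tilde\ph)=0 .
\end{equation}

The next lemma also follows from a theorem of Gauduchon on Einstein--Weyl manifolds~\cite{Gauduchon}. We give a direct argument.

\begin{lemma} \label{lem:cone}
Let $\tilde\ph$ be a torsion-free $\G$ structure of weight $3$ on $C(M)$, and let $\tilde r$ be the distance from the vertex in its metric $\tilde g$. Then $\{\tilde r=1\}$ is diffeomorphic to $M$, and $\tilde\ph$ is the cone over a nearly K\"ahler structure on it.
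\end{lemma}
\begin{proof}
The metric $\tilde g$ is Ricci-flat and uniformly equivalent to a cone metric. So its completion has a single vertex, and $\tilde r$ is a Lipschitz function of weight $1$. Every point is joined to the vertex by a minimizing geodesic. Applying Laplacian comparison from points on this geodesic that tend to the vertex, we find that $\tilde r^{-5}$ is subharmonic in the barrier sense, and hence as a distribution.

The $6$-form $*d(\tilde r^{-5})$ has weight $0$, so its differential has total mass zero on the compact manifold $C(M)/(r\sim2r)$. Therefore $\tilde r^{-5}$ is harmonic. Thus $\tilde r$ is smooth and $\mathrm{Hess}\,\tilde r^2$ has trace $14$. Bochner's formula gives $|\mathrm{Hess}\,\tilde r^2|^2=28$, so $\mathrm{Hess}\,\tilde r^2=2\tilde g$. Hence $\tilde g$ is the Riemannian cone over $\{\tilde r=1\}$, which is a graph over $M$. A parallel $\G$ structure on a Riemannian cone has the form~\eqref{eq:cone}.
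\end{proof}

\subsection{The homogeneous structure on $S^3\times S^3$} \label{subsec:M0}

Regard $\SU2$ as the unit quaternions, and let $M_0=\SU2^3/\SU2$ be the quotient by the diagonal. Put $z=e^{2\pi\sqrt{-1}/3}$. Left translation, followed by $(v_1,v_2,v_3)\mapsto v_1+zv_2+z^2v_3$, identifies the tangent space at $[g_1,g_2,g_3]$ with $\mathrm{Im}\,\mathbb H\otimes\C$. The homogeneous nearly K\"ahler structure $(\omega_0,\Omega_0)$ has $J=\pm\sqrt{-1}$, and its metric is $\frac49$ times the standard one. This is the normal metric induced by $\frac23\sum|v_i|^2$, which is $-\frac1{12}$ times the Killing form. Its algebra of Killing fields is $\mathfrak{su}(2)^3$. (See~\cite{MS}.) We write $\ph_0,\psi_0$ for the forms~\eqref{eq:cone}.

The circle $(e^{\qi t},1,1)$ acts freely, with orbits of length $4\pi/3$. Let $\xi$ be its unit generator and $\theta_0=\xi^\flat$. The quotient is $X=S^2\times S^3$, with the quotient metric and with coordinates
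$$q=g_3g_1^{-1}\qi\, g_1g_3^{-1}\in S^2\subset\mathrm{Im}\,\mathbb H,\qquad p=g_2g_3^{-1}\in S^3 .$$
The element $\sigma=(\qj,\qi,\qi)$ is an involution of $M_0$ that reverses $\xi$. It acts on $X$ by $(q,p)\mapsto(-\qi q\qi^{-1},\qi p\qi^{-1})$, hence by $-1$ on $H^2(X)$ and by $+1$ on $H^3(X)$. The elements $(1,a,a)$ with $a\in\{\pm1,\pm\qi,\pm\qj,\pm\qk\}$ act on $X$ by simultaneous conjugation, through a Klein four-group $K$ that commutes with $\sigma$. Let $G$ be the group generated by these elements, $\sigma$, and the circle.

Consider the three disjoint $K$-invariant surfaces
$$S=\{(q,e^{\pi q/6})\},\qquad S'=\sigma S=\{(q,e^{-\pi q/6})\},\qquad T=\mathrm{Fix}(\sigma)=\{(q,e^{\qi t}):q\perp\qi\},$$
and let $\Sigma$ be their union. The sphere $S$ generates $H_2(X;\Z)$, and the torus $T$ is null-homologous.

\begin{lemma} \label{lem:surfaces}
The horizontal lifts of the tangent planes of $\Sigma$ are complex lines in $TM_0$. Moreover, $\Delta_S-12$ is invertible on $K$-invariant functions on $S$.
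\end{lemma}
\begin{proof}
The torus $T$ is covered by the fixed surface of $\sigma$ in $M_0$. This surface is $J$-invariant, and it is orthogonal to $\xi$ because $\sigma_*\xi=-\xi$.

The sphere $S$ is an orbit of $\{(1,a,a):a\in\SU2\}$. At a point $[g_1,p,1]$ above $S$, an imaginary quaternion $w\perp q$ generates the vector $(0,p^{-1}wp,w)$. Let $I$ be left multiplication by $q$ on $q^\perp$. Then this vector is
$$z\,(e^{-\pi I/3}+z)\,w\in q^\perp\otimes\C .$$
It is horizontal, because $\xi$ is a multiple of $q$. The operator $e^{-\pi I/3}+z$ vanishes on one eigenspace of $I$ and equals $\sqrt{-3}$ on the other. Hence these vectors fill a complex line, and have squared length $\frac49\cdot\frac32|w|^2=\frac23|w|^2$. The case of $S'$ follows by applying $\sigma$.

Since $q$ moves with speed $2|w|$, the sphere $S$ is round with curvature $6$. So the kernel of $\Delta_S-12$ consists of the linear functions of $q$, and no nonzero linear function is $K$-invariant.
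\end{proof}

Moroianu--Semmelmann~\cite{MS} proved that $M_0$ has no infinitesimal deformations. That is, $12$ is not an eigenvalue of $\Delta$ on coclosed primitive $(1,1)$-forms. We need the following consequence.

\begin{lemma} \label{lem:rigid}
Every $G$-invariant $2$-form $a$ on $M_0$ with $d^*da=12a$ is a multiple of $\omega_0$.
\end{lemma}
\begin{proof}
The equation implies that $r^3a$ and $d(r^3a)$ are coclosed on the cone. So $r^3a$ is harmonic, and therefore so is the $1$-form $Y=*(r^3a\w\psi_0)$, which has weight $2$. The harmonic function $d^*Y$ has weight $0$, so it is constant. The solution $a=\omega_0$ gives $Y=3r\,dr$, so after subtracting a multiple of $\omega_0$ we have $d^*Y=0$.

Now $Y(r\partial_r)$ is harmonic of weight $2$, so its restriction $u$ to $M_0$ satisfies $\Delta u=14u$. The eigenvalues on functions are Casimir eigenvalues $\frac32\sum n_i(n_i+2)\in\frac32\Z$, so $u=0$. Hence $Y=r^2y$ for a coclosed $1$-form $y$ on $M_0$ with $\Delta y=10y$. Since $\Ric=5g$, the form $y$ is Killing. But $\mathfrak{su}(2)^3$ has no nonzero $G$-invariant element, so $Y=0$. This says that $a$ is primitive of type $(1,1)$, and so $a=0$ by~\cite{MS}.
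\end{proof}

\subsection{The Taub--NUT and Atiyah--Hitchin spaces} \label{subsec:ALF}

Let $\rho=|x|$ on $\R^3$, and let $\varsigma$ be the area form of the unit sphere, pulled back to $\R^3\setminus0$. For $n\in\{1,-2\}$, consider the circle bundle over $\R^3\setminus0$ with a connection form $\vartheta$ of period $2\pi\e$ such that $d\vartheta=\frac{\e n}2\varsigma$. The Gibbons--Hawking forms
\begin{equation} \label{eq:GH}
\omega_i=\vartheta\w dx_i+h\,dx_j\w dx_k,\qquad \vol=h\,\vartheta\w dx_1\w dx_2\w dx_3,\qquad h=1+\frac{\e n}{2\rho},
\end{equation}
define a hyperk\"ahler structure where $h>0$.

For $n=1$, adding a point gives the Taub--NUT space. The lifts of rotations that preserve $\vartheta$ form a group $H_1=\mathrm U(2)$ of isometries, which rotates the $\omega_i$.

For $n=-2$, the map $x\mapsto-x$ lifts to an involution that reverses $\vartheta$. The quotient of $\{\rho\gg\e\}$ is the end of the simply connected Atiyah--Hitchin space, up to errors that decay exponentially in $\rho/\e$ with all derivatives~\cite{AH,GM}; see also~\cite[Section 3]{Foscolo}. The lifts of rotations that commute with the involution form a group $H_{-2}=\mathrm{SO}(3)\times\Z_2$, which acts on the whole space. The factor $\Z_2$ is generated by the \emph{half-turn} of the circle fibres. It acts freely, with quotient the moduli space of centred $2$-monopoles. The Atiyah--Hitchin space is a plane bundle over an invariant \emph{core} $2$-sphere, whose complement is equivariantly diffeomorphic to the end.

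We write $Z_\e$ for either space. It is $Z_1$ with lengths multiplied by $\e$. On $Z_\e$ we modify $\rho$ in the region $\rho\lesssim\e$ so that it is smooth, invariant, and comparable to $\e$ there. Here and later, $\beta=\OO(F)$ means that $|\nabla^l\beta|\le C_l\,\rho^{-l}F$ for all $l\geq0$, with constants independent of $\e$.

\begin{prop}[{\cite[Sections 3.1 and 4.2]{Hitchin}, \cite{Sen1}}] \label{prop:L2}
On each of the two spaces, the $L^2$ harmonic forms are the multiples of a single anti-self-dual $2$-form. On the Taub--NUT space this form is $\kappa=d(h^{-1}\vartheta)$. On the Atiyah--Hitchin space it changes sign under the half-turn.
\end{prop}

\begin{lemma} \label{lem:primitives}
There are $H_n$-equivariant forms $\mathsf a_i,\mathsf c=\OO(\rho)$ on $Z_\e$ with $d\mathsf a_i=\omega_i$ and $d\mathsf c=\vol$. On the end they agree, up to $\OO(\e^2/\rho)$, with
\begin{equation} \label{eq:primitives}
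-x_i\vartheta+\Big(\frac12+\frac{\e n}{2\rho}\Big)\tau_i\quad\text{and}\quad-\Big(\frac{\rho^3}3+\frac{\e n\rho^2}4\Big)\vartheta\w\varsigma,\qquad\text{where }\tau_i=x_jdx_k-x_kdx_j .
\end{equation}
\end{lemma}
\begin{proof}
By scaling, take $\e=1$. Since $d(\tau_i/\rho)=\rho^{-1}dx_j\w dx_k+x_i\varsigma$, the forms~\eqref{eq:primitives} are primitives of~\eqref{eq:GH}. Integrating the exponentially small errors from infinity gives primitives of the true forms on the end.

Global primitives also exist. Indeed $H^4(Z_1)=0$, and the classes $[\omega_i]$ vanish because they are rotated by a connected group. The end has $b^1=0$, and its third cohomology is spanned by $\vartheta\w\varsigma=\OO(\rho^{-2})$. So we can correct the global primitives by exact forms to obtain the stated asymptotics. Finally we average over $H_n$.
\end{proof}

%%%%%%%%%%%%
\section{A perturbation theorem} \label{sec:perturb}
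%%%%%%%%%%%%

Joyce~\cite[Section 10.3]{Joyce} observed that on a compact $7$-manifold one may discard the terms $f$ and $\alpha$ in~\eqref{eq:DTheta} when solving $d\Theta(\tilde\ph)=0$, because integration by parts shows afterwards that they contribute nothing. On a cone the same integration by parts leaves a lower order term. We first show that an eigenvalue bound controls it.

\begin{lemma} \label{lem:trick}
There is a universal $\delta>0$ with the following property. Let $M$ have an $\SU3$ structure with $\Delta\ge\frac92$ on $1$-forms. Let $\ph',\psi'$ be smooth closed forms of weights $3,4$ with $|\ph'-\ph|,|\psi'-\psi|\le\delta$. Let $c\in\R$, and let $f$ and $\alpha$ be a function of weight $0$ and a $1$-form of weight $1$, both in $W^{1,2}$. If $\lambda=df+c\,dr/r$ and $\beta=d\alpha$ satisfy
$$|\pi_7(\lambda\w\psi+\beta\w\ph)|\le\delta(|\lambda|+|\beta|)$$
almost everywhere, then $\lambda=0$ and $\beta=0$.
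\end{lemma}
\begin{proof}
Put $\nu=\|\lambda\|+\|\beta\|$ and $\pi_7\beta=\iota_Y\ph$. By~\eqref{eq:2forms} we have $\|\lambda+2Y\|\le C\delta\nu$. For a function $u$ on $M$, Stokes' theorem for $r^{-5}u\,\beta\w\psi'$ then gives
$$|\ip{du-5u\,dr}{\lambda}|\le C\delta\nu(\|du\|+\|u\|).$$
Take $u=1$, and then take $u$ to be $f$ minus its mean, for which $\frac92\|u\|^2\le\|du\|^2$. We obtain $\|\lambda\|+\|Y\|\le C\delta\nu$. Hence $\|\beta\w\ph'+*\beta\|\le C\delta\nu$.

Since $\beta$ is closed of weight $1$, we can write $\beta=d(r\mu)=dr\w\mu+r\,d\mu$ for a $1$-form $\mu$ on $M$. Stokes' theorem for $r^{-5}u\,dr\w\beta\w\ph'$ and for $r^{-4}\mu\w\beta\w\ph'$ gives
$$|\ip{du}{\mu}|\le C\delta\nu\|du\|,\qquad \big|\,\|d\mu\|^2-4\|\mu\|^2\big|\le C\delta\nu^2 .$$
By the first inequality, the exact part of $\mu$ has norm at most $C\delta\nu$. So the eigenvalue bound gives $\|d\mu\|^2\ge\frac92\|\mu\|^2-C\delta\nu^2$. With the second inequality this yields $\nu^2\le C\delta\nu^2$. The constant $C$ is universal, so $\nu=0$ for small $\delta$.
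\end{proof}

Now let $M_\e$ be a sequence of compact $6$-manifolds with $\SU3$ structures, indexed by numbers $\e\to0$, each invariant under a finite group $\Gamma$. We make the following assumptions for small $\e$.
\begin{enumerate}
\item[(H1)] The diameters are bounded. After rescaling the metric to $\e^{-2}g$, the injectivity radius is bounded below, and the curvature and the torsion are bounded with all derivatives.
\item[(H2)] For each $\delta>0$ there is $s_0>0$ such that, for small $\e$, every ball of radius $s_0$ has an open embedding into a complete Riemannian product $\R^2\times Z$ under which the metrics differ by at most $\delta$ in $C^0$. The factor $Z$ may depend on the ball and on $\e$.
\item[(H3)] We have $\Delta\ge\frac92$ on $1$-forms.
\item[(H4)] There is $\delta_0>0$ such that $|\ip a\omega|\ge\delta_0\|a\|\|\omega\|$ for all $a$ in the span $\mathcal E$ of the invariant eigen-$2$-forms of $d^*d$ with eigenvalues in $[12-\delta_0,12+\delta_0]$.
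\end{enumerate}
Let $C^{1/2}_\e$ be the H\"older norm with the seminorm multiplied by $\e^{1/2}$. Fix $\gamma=\frac{11}{12}$ and set
$$\nn E=\|E\|_{C^{1/2}_\e}+\e^{\gamma-3}[E],\qquad [E]=\sup_{x\in M_\e,\ s\ge\e}s^{-\gamma}\|E\|_{L^2(B_s(x))} .$$

\begin{thm} \label{thm:perturb}
Assume \textup{(H1)--(H4)}. Let $\ph',\psi'$ be smooth invariant closed forms on $C(M_\e)$ of weights $3,4$ such that
$$\|\ph'-\ph\|_{C^{1/2}_\e}\to0,\qquad\nn{\Theta(\ph')-\psi'}\to0 .$$
Then for small $\e$ there is a torsion-free $\G$ structure $\tilde\ph$ of weight $3$ on $C(M_\e)$, and $\|\tilde\ph-\ph\|_{C^0}\to0$.
\end{thm}
\begin{proof}
We first solve a linear problem. Given an invariant $4$-form $E$ of weight $4$, we find an invariant $3$-form $\chi$ of weight $3$ and a constant $c$, both linear in $E$, such that
\begin{equation} \label{eq:linear}
d\chi=0,\qquad d(*\chi-E)+c\,\frac{dr}r\w\psi'=0,
\end{equation}
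and $\nn\chi\le C\nn E$. Write $\chi=r^2dr\w a+r^3b$ and $E=r^4E_4-r^3dr\w E_3$, and decompose $\psi'$ in the same way as $E$. Then $d\psi'_4=0$, and~\eqref{eq:linear} becomes the following system on $M_\e$:
\begin{equation} \label{eq:system}
da=3b,\qquad d(*b-E_3)+4(*a-E_4)+c\,\psi'_4=0 .
\end{equation}
These equations imply $db=0$ and $d(*a-E_4)=0$.

\emph{Step 1: the $L^2$ estimate.} The weak form of~\eqref{eq:system} is
$$\ip{da}{dv}-12\ip av=3c\int v\w\psi'_4+3\int dv\w E_3-12\int v\w E_4\qquad\text{for all $2$-forms }v .$$
Note that $\psi_4'-*\omega\to0$ uniformly. By (H4) we have $\dim\mathcal E\le1$, and we can choose $c$ so that the right side vanishes on $\mathcal E$, with $|c|\,\|\omega\|\le C\|E\|$. The spectral theorem then gives an invariant solution $a\perp\mathcal E$. Thus
\begin{equation} \label{eq:L2}
\|\chi\|+|c|\,\Vol(M_\e)^{1/2}\le C\|E\|\le C[E].
\end{equation}

\emph{Step 2: the estimate on small balls.} We use Campanato's iteration~\cite[Chapter III]{Giaquinta}. Let $\beta$ be $a$ or $b$, and let $E'$ be $E_4$ or $E_3$, respectively. By~\eqref{eq:system} and~\eqref{eq:L2},
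$$\|d\beta\|+\|d(*\beta-E')\|\le C[E].$$
Take $\delta$ and $s_0$ as in (H2), and let $\e\le s\le s_0$. Inside $B_s=B_s(x)$ choose a product $U\subset\R^2\times Z$ of balls of radius $s/4$ centred at $x$. Let $y$ be the coordinate on $\R^2$, and let $D=d+d^*$ for the product metric. Forms $w$ with compact support in $U$ satisfy
\begin{equation} \label{eq:product}
\|Dw\|^2=\|dw\|^2+\|d^*w\|^2=\|\partial_yw\|^2+\|D_Zw\|^2,\qquad\text{and hence}\qquad\|w\|\le Cs\|Dw\| .
\end{equation}
Write $\beta=\beta_1+\beta_2$ on $U$, where $\beta_1$ is the orthogonal projection onto the closure of the space of such forms $Dw$. Then $D\beta_2=0$. Integrating $\ip\beta{Dw}$ by parts and using~\eqref{eq:product}, we get
$$\|\beta_1\|\le C\big(\delta\|\beta\|_{L^2(B_s)}+\|E'\|_{L^2(B_s)}+s[E]\big).$$
Since $D$ commutes with $\partial_y$, we can apply~\eqref{eq:product} to cutoffs of $\beta_2$ and of $\partial_y\beta_2$. On the product of balls of half the radius, this bounds the $L^2$ norm of $\partial_y^l\beta_2$ by $Cs^{-l}\|\beta_2\|$ for $l\le2$. The Sobolev inequality in the two variables $y$ then bounds the $L^2$ norm of $\beta_2$ on each slice $\{y=\mathrm{const}\}$ by $Cs^{-1}\|\beta_2\|$. For small $\tau$ we conclude that
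$$\|\beta\|_{L^2(B_{\tau s})}\le C_0(\tau+\delta)\|\beta\|_{L^2(B_s)}+Cs^\gamma[E],$$
where $C_0$ is universal. Fix $\tau=\delta$ so small that $2C_0\tau\le\frac12\tau^\gamma$. Iterating from $s=s_0$, where~\eqref{eq:L2} applies, gives $[\chi]\le C[E]$.

\emph{Step 3: the H\"older estimate.} The equations for $(a,b)$ form an elliptic system with principal part $d+d^*$. By (H1), Schauder estimates on balls of radius $\e$ give
$$\|\chi\|_{C^{1/2}_\e}\le C\big(\e^{\gamma-3}[\chi]+\|E\|_{C^{1/2}_\e}+\e|c|\big).$$
Since $\Vol(M_\e)\ge C^{-1}\e^6$, equation~\eqref{eq:L2} gives $\e|c|\le C\e^{-2}[E]$. Hence $\nn\chi\le C\nn E$.

\emph{Step 4: the nonlinear equation.} With $*$, $f$, and $\alpha$ defined by $\ph$, put
$$\mathcal R(\chi)=\Theta(\ph'+\chi)+*\chi-(1+f(\chi))\psi'-\alpha(\chi)\w\ph' .$$
Then $\mathcal R(0)=\Theta(\ph')-\psi'$, and~\eqref{eq:DTheta} shows that for small $\chi_1,\chi_2$,
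$$\nn{\mathcal R(\chi_1)-\mathcal R(\chi_2)}\le C\big(o(1)+\nn{\chi_1}+\nn{\chi_2}\big)\nn{\chi_1-\chi_2}.$$
The contraction principle gives a solution of~\eqref{eq:linear} with $E=\mathcal R(\chi)$ and $\nn\chi\to0$. The fibre derivative of $\mathcal R$ is small, so this system is overdetermined elliptic. Difference quotients and Schauder estimates show that $\chi$ is smooth. The closed form $\tilde\ph=\ph'+\chi$ satisfies
$$d\Theta(\tilde\ph)=\Big(d(f(\chi))+c\,\frac{dr}r\Big)\w\psi'+d(\alpha(\chi))\w\ph' .$$
By~\eqref{eq:bianchi} and (H3), Lemma~\ref{lem:trick} applies for small $\e$, so the right side vanishes.
\end{proof}

\begin{rmk}
Without Step 2, this argument would require the error to be $o(\e^3)$ in $L^2$, whereas ours will be of order $\e^{13/6}$. Platt~\cite{Platt} used a local product structure to improve Joyce's estimates for the Kummer construction, by means of weighted H\"older spaces. Step 2 uses no information about the factor $Z$.
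\end{rmk}

%%%%%%%%%%%%
\section{Approximate solutions} \label{sec:approx}
%%%%%%%%%%%%

In this section we construct the manifolds $M_\e$ and the forms $\ph',\psi'$. We fix a large integer $N$ and put
$$\e=\frac2{3N},\qquad R=\e^{2/3}.$$
We assign $n=1$ to $S$ and $S'$, and $n=-2$ to $T$.

\subsection{The glued manifolds} \label{subsec:manifolds}

Let $L=C(\Sigma)$. Orient $\Sigma$ using Lemma~\ref{lem:surfaces}, and take local oriented orthonormal coframes $e^1=dr,e^2,e^3$ of weight $1$ on $L$. The horizontal lifts of the tangent spaces of $L$ are associative. The subgroup $\SU2\subset\G$ that fixes an associative plane acts simply transitively on its unit normal vectors. Hence there are unique orthonormal fibre coordinates $x_1,x_2,x_3$ on the normal bundle of $\Sigma$ such that, at points above $L$,
\begin{equation} \label{eq:frame}
\ph_0=e^{123}-r^2\sum e^i\w(\theta_0\w dx_i+dx_j\w dx_k).
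\end{equation}
This identifies the normal bundle with $\R\oplus T\Sigma$, which we equip with the Levi-Civita connection. The identification commutes with $K$ and anticommutes with $\sigma$.

The exponential map gives a tubular neighbourhood of $\Sigma$, with projection $\pi$ to $\Sigma$. We extend $\rho=|x|$ to a positive invariant function on $X\setminus\Sigma$. Forms on the fibres are extended to the tube using the connection. Adding to $\varsigma$ the product of $\pm x_1/\rho$ with the curvature form of $\Sigma$ gives a closed form $\bar\varsigma$ on the punctured tube.

For any coefficient ring $\Bbbk$, taking degrees on the spheres linking $S,S',T$ gives an exact sequence
\begin{equation} \label{eq:H2}
0\to H^2(X;\Bbbk)\to H^2(X\setminus\Sigma;\Bbbk)\to\{(n_S,n_{S'},n_T)\in\Bbbk^3:n_S=n_{S'}\}\to0 .
\end{equation}
Indeed, $\sigma$ acts trivially on $H^3(X)$ and reverses the coorientation of $\Sigma$. So the Poincar\'e duals of $S$ and $S'$ are opposite generators, while that of $T$ is zero.

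\begin{lemma} \label{lem:F}
There is a closed $K$-invariant $2$-form $F$ on $X\setminus\Sigma$ such that $[F/2\pi]$ is integral, $\sigma^*F=-F$, and $F=\frac n2\bar\varsigma+\pi^*F_\Sigma$ near $\Sigma$ for a $2$-form $F_\Sigma$ on $\Sigma$.
\end{lemma}
\begin{proof}
By~\eqref{eq:H2} there is an integral class $\mathsf e$ with degrees $(1,1,-2)$. The class $\mathsf e+\sigma^*\mathsf e$ lies in $H^2(X)$ and is $\sigma$-invariant, so it vanishes. The map $k\mapsto k^*\mathsf e-\mathsf e$ is a homomorphism $K\to H^2(X;\Z)=\Z$, so it vanishes too. The second real cohomology of the punctured tube is spanned by $\bar\varsigma$ and $H^2(\Sigma)$. So $2\pi\mathsf e$ has a representative of the stated form near $\Sigma$, and we average it.
\end{proof}

Let $P\to X\setminus\Sigma$ be the circle bundle with a connection form $\theta_\e$ of period $2\pi\e$ such that
$$d\theta_\e=d\theta_0+\e F .$$
It exists because $\theta_0$ has period $2\pi\e N$. Since $X\setminus\Sigma$ is simply connected, the elements of $K$ lift to maps of $P$ that preserve $\theta_\e$, and $\sigma$ lifts to a map $\hat\sigma$ that reverses $\theta_\e$. These lifts are unique up to the circle action.

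Radial integration in the tube gives $d\theta_0=\pi^*(d\theta_0|_\Sigma)+d\eta$, where $\eta$ is smooth and vanishes along $\Sigma$. The connection $\vartheta=\theta_\e-\eta$ has curvature
\begin{equation} \label{eq:curv}
d\vartheta=\tfrac{\e n}2\bar\varsigma+\pi^*\varpi,\qquad\varpi=d\theta_0|_\Sigma+\e F_\Sigma .
\end{equation}
On each normal fibre, $(P,\vartheta)$ is therefore the bundle of Section~\ref{subsec:ALF}. Over $T$, the restriction of $\hat\sigma$ to a fibre is conjugate to the involution described there. Since $\hat\sigma^2$ is a constant rotation, it follows that $\hat\sigma^2=1$.

The curvature~\eqref{eq:curv} has no mixed components, so parallel transport along $\Sigma$ preserves the fibrewise connections. Thus the two ends of $P/\hat\sigma$ are associated to a principal $H_1$-bundle over $S$ and a principal $H_{-2}$-bundle over $T$, each with a connection. We define $M_\e$ by filling in these ends with the associated bundles of Taub--NUT and Atiyah--Hitchin spaces $Z_\e$. The function $\rho$ is extended to $M_\e$ as in Section~\ref{subsec:ALF}.

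Each element of $K$ has exactly two lifts that commute with $\hat\sigma$. These lifts form a group $\Gamma$ of order $8$ acting on $M_\e$, which contains the half-turn.

Replacing $\theta_0$ by $\theta_\e$ turns a $G$-invariant form on $M_0$, defined away from $\Sigma$, into a $\Gamma$-invariant form on $P/\hat\sigma$. We call this \emph{transplanting}. Under it, the exterior derivative of $P/\hat\sigma$ corresponds to
\begin{equation} \label{eq:twisted}
d+\e F\w\iota_\xi .
\end{equation}
Transplanting $(\omega_0,\Omega_0)$ gives the \emph{outer} $\SU3$ structure. On the $Z_\e$-bundles we have the \emph{inner} $\SU3$ structure, whose cone is
\begin{equation} \label{eq:inner}
\ph_{\rm in}=e^{123}-r^2\sum e^i\w\omega_i,\qquad\psi_{\rm in}=\Theta(\ph_{\rm in})=r^4\vol_Z-r^2\sum e^{jk}\w\omega_i .
\end{equation}
These structures have the following properties.
\begin{enumerate}
\item[(i)] Over a disc of radius $s$ in $S$ or $T$, in radial gauge, the inner structure differs from the product $\R^2\times Z_\e$ by $\OO(s+\rho)$. This is because, by~\eqref{eq:curv}, the curvature of the principal bundle acts on $Z_\e$ by vector fields that are $\OO(1)$.
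\item[(ii)] The outer structure locally differs from that of $M_0$ by $\OO(\e/\rho)$, because $F$ has local primitives that are $\OO(1/\rho)$.
\item[(iii)] For $\rho\ge C\e$, the two structures differ by $\OO(\rho+\e/\rho)$, by~\eqref{eq:GH} and~\eqref{eq:frame}.
\end{enumerate}
We give $M_\e$ the inner structure on $\{\rho\le R\}$ and the outer structure on $\{\rho\ge2R\}$. In between, where they differ by $\OO(\e^{1/3})$, we interpolate with a cutoff and project to the nearest $\SU3$ structure. The result is $\Gamma$-invariant.

\begin{lemma} \label{lem:geometry}
The manifolds $M_\e$ satisfy \textup{(H1)} and \textup{(H2)}. Moreover,
$$|\mathrm{Rm}|\le C\rho^{-2},\qquad|\Ric-5g|\le C\e^{1/3}\rho^{-2},\qquad2N\,\Vol(M_\e)\to\Vol(M_0).$$
\end{lemma}
\begin{proof}
Condition (H1) and the displayed statements follow from (i)--(iii), since $Z_\e$ is Ricci-flat and $M_0$ has $\Ric=5g$. For (H2), fix a small $s_1$. On a ball of radius $s_1$ about a point with $\rho\le s_1$, the metric is within $C(s_1+\e^{1/3})$ of $\R^2\times Z_\e$. About a point with $\rho\ge s_1$, the curvature of $\theta_\e$ is bounded for small $\e$. So in radial gauge, a ball of radius $s_0\ll s_1$ is within $Cs_0$ of a flat product $\R^5\times S^1$.
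\end{proof}

\subsection{The first order correction} \label{subsec:first}

On the cone over the $Z_\e$-bundles, define forms of weights $3$ and $4$ by
$$A_Z=r^2\sum e^i\w\mathsf a_i,\qquad B_Z=r^4\mathsf c-r^2\sum e^{jk}\w\mathsf a_i .$$
Their vertical derivatives are the terms in~\eqref{eq:inner}. All other terms in their derivatives are $\OO(\rho)$, by Lemma~\ref{lem:primitives} and the curvature bound in (i). Thus
\begin{equation} \label{eq:inner-closed}
e^{123}+dA_Z=\ph_{\rm in}+\OO(\rho),\qquad dB_Z=\psi_{\rm in}+\OO(\rho).
\end{equation}
The expressions~\eqref{eq:primitives} are affine in $\e$ for fixed $\vartheta$, and $\vartheta$ is the transplant of $\theta_0-\eta$. So up to $\OO(\e^2/\rho)$, the forms $A_Z$ and $B_Z$ are the transplants of $\hat A_0+\e\hat A_1$ and $\hat B_0+\e\hat B_1$, where the hatted forms are defined near $L$ in $C(M_0)$ and do not depend on $\e$. The forms $\hat A_0,\hat B_0$ are smooth and vanish above $L$. The coefficients of $\hat A_1,\hat B_1$ are smooth in the polar coordinates $(\rho,x/\rho)$.

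In the next statement, $\equiv$ means equality near $L$ up to the pullback of a smooth homogeneous form on $L$.

\begin{prop} \label{prop:first}
There are $G$-invariant $2$-forms $A_0,A_1$ of weight $3$ and $3$-forms $B_0,B_1$ of weight $4$ on $C(M_0)$, smooth away from $L$, such that $dA_0=\ph_0$, $dB_0=\psi_0$, and
$$A_0\equiv\hat A_0+\OO(\rho^2),\quad B_0\equiv\hat B_0+\OO(\rho^2),\quad A_1\equiv\hat A_1+\OO(\rho^{3/4}),\quad B_1\equiv\hat B_1+\OO(\rho^{3/4}).$$
The pullback terms in $A_0$ and $B_0$ have differentials $e^{123}$ and $0$. Moreover, the forms
\begin{equation} \label{eq:phi1}
\ph_1=dA_1+F\w\iota_\xi A_0,\qquad\psi_1=dB_1+F\w\iota_\xi B_0
\end{equation}
satisfy $\psi_1=D\Theta(\ph_1)$ away from $L$.
\end{prop}
\begin{proof}
By~\eqref{eq:frame}, the smooth closed forms $\ph_0-e^{123}-d\hat A_0$ and $\psi_0-d\hat B_0$ vanish at points above $L$. Radial integration gives primitives that are $\OO(\rho^2)$, and this defines $A_0,B_0$ near $L$. Two primitives of the same nonzero weight differ by an exact form, so $A_0,B_0$ extend to smooth global primitives.

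\emph{Step 1: the singular part.} Begin by taking $A_1,B_1$ to be cutoffs of $\hat A_1,\hat B_1$. Using the formula for $d(\tau_i/\rho)$, we find that up to forms which are smooth in polar coordinates,
$$\ph_1=-\frac n{2\rho}\,r^2\sum e^i\w dx_{jk},\qquad\psi_1=\frac n{2\rho}\Big(r^4\theta_0\w dx_{123}-r^2\sum e^{jk}\w dx_{jk}\Big).$$
These are $n/2\rho$ times the derivatives of~\eqref{eq:inner} with respect to $h$ at $h=1$. Since $\psi_{\rm in}=\Theta(\ph_{\rm in})$ for every $h$, the error $E=D\Theta(\ph_1)-\psi_1$ is smooth in polar coordinates.

\emph{Step 2: removing the error.} The preimage of $\Sigma$ has codimension $3$ in $M_0$. Let $I^m$ be the space of distributions that are smooth away from it, and near it are Fourier transforms in $x$ of symbols of order $m$ depending smoothly on the other variables. A pseudodifferential operator of order $l$ maps $I^m$ to $I^{m+l}$ \cite[Section 18.2]{Hormander}. We have $E\in I^{-3}\subset W^{1,2}$. An element of $I^{-4}$ is the sum of a smooth function and a term that is $\OO(\rho|\log\rho|)$, hence $\OO(\rho^{3/4})$.

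By Lemma~\ref{lem:rigid}, we can solve~\eqref{eq:linear} $G$-invariantly on $M_0$ with $\psi'=\psi_0$, as in Step 1 of Theorem~\ref{thm:perturb}. The system is elliptic, so $\chi\in I^{-3}$. Put
$$\chi'=D\Theta(\ph_1+\chi)-\psi_1=E-*\chi+f(\chi)\psi_0+\alpha(\chi)\w\ph_0\in I^{-3}.$$
Then $d\chi'=\lambda\w\psi_0+\beta\w\ph_0$, with $\lambda=d(f(\chi))+c\,dr/r$ and $\beta=d(\alpha(\chi))$.

Away from $L$, write $F=d\mu$ locally. By~\eqref{eq:phi1}, the forms $\ph_1+\chi+\mu\w\iota_\xi\ph_0$ and $\psi_1+\mu\w\iota_\xi\psi_0$ are closed. Since $\Theta$ is $\mathrm{GL}(7)$-equivariant, $D\Theta(\mu\w\iota_\xi\ph_0)=\mu\w\iota_\xi\psi_0$. So $\chi'$ is locally $D\Theta$ of a closed form, minus a closed form. The linearization of~\eqref{eq:bianchi} gives $\pi_7d\chi'=0$ away from $L$. Lemma~\ref{lem:trick} now shows that $d\chi'=0$ everywhere.

The forms of a fixed nonzero weight make up an acyclic elliptic complex on $M_0$. By Hodge theory, $\chi$ and $\chi'$ have invariant primitives $A'+\OO(\rho^{3/4})$ and $B'+\OO(\rho^{3/4})$ in $I^{-4}$, with $A',B'$ smooth. Adding these to $A_1,B_1$ achieves $\psi_1=D\Theta(\ph_1)$. It remains to put $A'$ and $B'$ in the required form.

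\emph{Step 3: moving the sphere.} For a smooth $G$-invariant vector field $V$ on $M_0$, we may add $\iota_V\ph_0$ to $A'$ and $\iota_V\psi_0$ to $B'$, because $D\Theta(\mathcal L_V\ph_0)=\mathcal L_V\psi_0$. Suppose that $V=\sum v_i\partial_{x_i}$ above $\Sigma$, and put $v=r^2\sum v_ie^i$. By~\eqref{eq:frame}, this changes the restrictions $\iota_\xi A'|_L$ and $\iota_\xi B'|_L$ by $v$ and $*_Lv$.

We choose $v$ so that both restrictions become closed. Over $T$ they vanish, since $\sigma$ fixes $T$ and reverses $\xi$, and we take $v=0$. Over $S$ we take $v=-\iota_\xi A'|_L+d(r^3u)$. We have
$$d*_Ld(r^3u)=r\,(12u-\Delta_Su)\,\vol_L .$$
So by Lemma~\ref{lem:surfaces} there is a $K$-invariant $u$ for which the second restriction is closed as well. Over $S'$ we define $V$ by symmetry.

Now write $\iota_\xi A'|_L=d\mu'$ with $\mu'$ homogeneous. The restriction of $A'+d(\theta_0\w\pi^*\mu')$ to the preimage of $L$ is pulled back from $L$. By the radial homotopy formula, $A'$ is therefore, near $L$, the sum of a pullback from $L$, a smooth exact form, and a term $\OO(\rho)$. We remove the exact form by subtracting the differential of an invariant cutoff of its primitive, which does not change $\ph_1$. The same argument applies to $B'$.
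\end{proof}

\subsection{The error estimate} \label{subsec:error}

\begin{prop} \label{prop:error}
There are $\Gamma$-invariant closed forms $\ph',\psi'$ of weights $3,4$ on $C(M_\e)$ such that $\ph'-\ph=\OO(\e^{1/3})$ and $\nn{\Theta(\ph')-\psi'}\le C\e^{1/12}$.
\end{prop}
\begin{proof}
On $\{\rho\ge2R\}$, let $A$ be the transplant of $A_0+\e A_1$. On $\{\rho\le R\}$, let $A$ be $A_Z$ plus the pullback terms of $A_0+\e A_1$. In between, these two forms differ by
$$\OO(R^2+\e R^{3/4}+\e^2/R)=\OO(R^2),$$
and we interpolate with a cutoff. Define $B$ in the same way, and put $\ph'=dA$ and $\psi'=dB$.

On $\{\rho\le2R\}$, equation~\eqref{eq:inner-closed} gives $\ph'=\ph_{\rm in}+\OO(R)$ and $\psi'=\psi_{\rm in}+\OO(R)$. On $\{\rho\ge2R\}$, equation~\eqref{eq:twisted} gives
$$\ph'=\ph_0+\e\ph_1+\OO(\e^2/\rho^2),\qquad\psi'=\psi_0+\e\psi_1+\OO(\e^2/\rho^2),$$
where $\ph_1=\OO(1/\rho)$ and $\psi_1=D\Theta(\ph_1)$. This proves the first claim. Since $R=\e^2/R^2$, it also shows that
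$$E=\Theta(\ph')-\psi'=\OO\big(\e^2(\rho+R)^{-2}\big)$$
on all of $M_\e$. Integrating over the fibres of the tube, we get
$$\|E\|^2_{L^2(B_s)}\le Cs^2\int_0^1\frac{\e^4}{(\rho+R)^4}\,\e\rho^2\,d\rho\le Cs^2\,\frac{\e^5}R=Cs^2\e^{13/3}.$$
Hence $\nn E\le C(R+\e^{\gamma-3+13/6})\le C\e^{1/12}$.
\end{proof}

%%%%%%%%%%%%
\section{The spectrum of the Hodge Laplacian} \label{sec:spectrum}
%%%%%%%%%%%%

We now verify the two spectral hypotheses of Theorem~\ref{thm:perturb}.

\begin{lemma} \label{lem:H3}
The manifolds $M_\e$ satisfy \textup{(H3)}.
\end{lemma}
\begin{proof}
Compactly supported functions on $Z_1$ satisfy $\|u/\rho\|\le C\|du\|$, by the radial Hardy inequality on the end and the Poincar\'e inequality on a compact set. This inequality is invariant under scaling. Applying it fibrewise to a cutoff of $u$ gives $\|u/\rho\|\le C(\|du\|+\|u\|)$ on $M_\e$. For a $1$-form $\mu$, Bochner's formula, Kato's inequality, and Lemma~\ref{lem:geometry} then give
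\[\ip{\Delta\mu}\mu\ge\|\nabla\mu\|^2+5\|\mu\|^2-C\e^{1/3}(\|\nabla\mu\|^2+\|\mu\|^2).\qedhere\]
\end{proof}

For $2$-forms, we show that an eigenform either survives in the limit on $M_0$, or concentrates along $S$ and yields an eigenfunction there. Lemmas~\ref{lem:rigid} and~\ref{lem:surfaces} deal with these two cases.

\begin{prop} \label{prop:H4}
The manifolds $M_\e$ satisfy \textup{(H4)}.
\end{prop}
\begin{proof}
Suppose not. Then along a sequence $\e\to0$ there are $\Gamma$-invariant $2$-forms $a$ with
$$\|a\|=1,\qquad d^*a=0,\qquad\|d^*da-12a\|\to0,\qquad\ip a\omega/\|\omega\|\to0 .$$
In particular $\|da\|\le C$. The Weitzenb\"ock formula for $\rho a$ and the bound $|\mathrm{Rm}|\le C\rho^{-2}$ give
\begin{equation} \label{eq:grad}
\|\rho\nabla a\|\le C .
\end{equation}
Let $\Lambda$ be a large constant. On $\{\rho\ge\Lambda\e\}$, let $\bar a$ be the average of $a$ over the circle fibres. Since $|\nabla\xi|\le C/\rho$, the Poincar\'e inequality on the fibres and~\eqref{eq:grad} give
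\begin{equation} \label{eq:average}
\|a-\bar a\|_{L^2(\rho\ge\Lambda\e)}\le C/\Lambda .
\end{equation}
We regard $\bar a$ as a $G$-invariant form on $M_0$. This multiplies squared $L^2$ norms for the outer metric by $2N$.

\emph{Step 1: the weak limit on $M_0$ is zero.} A subsequence of $(2N)^{-1/2}\bar a$ converges weakly to a $G$-invariant form $a_\infty$. By~\eqref{eq:twisted}, we have $d^*da_\infty=12a_\infty$ away from $\Sigma$, and both $a_\infty$ and $da_\infty$ lie in $L^2$. In codimension $3$ there are cutoffs whose gradients tend to zero in $L^2$, so the equation holds on all of $M_0$. Also $a_\infty\perp\omega_0$, because the fraction of the volume in $\{\rho\le s\}$ is at most $Cs^3+o(1)$. Lemma~\ref{lem:rigid} gives $a_\infty=0$.

\emph{Step 2: the mass concentrates at scale $\e$.} Choose a cutoff $\zeta$ with $\zeta=0$ for $\rho\le\Lambda\e$, $\zeta=1$ for $\rho\ge\Lambda^2\e$, and $|d\zeta|\le C/(\rho\log\Lambda)$. Since $b^2(M_0)=0$, Hodge theory on $M_0$ gives $\zeta\bar a=d\mu_1+*d\mu_3$, with $\mu_1,\mu_3$ invariant and $(2N)^{-1/2}\mu_l$ bounded in $W^{1,2}$. We transplant these forms to $M_\e$. Hardy's inequality on $M_0$ gives $\|\zeta\mu_l/\rho\|\le C$, and the same bound without $\zeta$ on the support of $\zeta$. Step 1 and Rellich's theorem give $\|\zeta\mu_l\|\to0$.

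On the support of $\zeta$ we have $|\e F|\le C/(\Lambda\rho)$, and the metric differs from the outer metric by at most $C/\Lambda+o(1)$. Hence on $M_\e$,
$$\|\zeta^2\bar a-d(\zeta\mu_1)-*d(\zeta\mu_3)\|\le\frac C{\log\Lambda}+o(1).$$
Now $\ip a{d(\zeta\mu_1)}=0$, and $|\ip a{*d(\zeta\mu_3)}|\le\|da\|\|\zeta\mu_3\|\to0$. Together with~\eqref{eq:average}, this gives
\begin{equation} \label{eq:concentrate}
\limsup_{\e\to0}\|a\|^2_{L^2(\rho\ge\Lambda^2\e)}\le\frac C{\log\Lambda}.
\end{equation}

\emph{Step 3: $a$ is almost harmonic on the fibres.} Let $\Pi$ be the projection onto the $L^2$ harmonic forms of $Z_\e$. For all $\Lambda,\delta>0$ there is a constant $C'$ such that compactly supported forms $w$ on $Z_\e$ satisfy
\begin{equation} \label{eq:fibre}
\|w-\Pi w\|_{L^2(\rho\le\Lambda^2\e)}\le\delta\|w\|+C'\e\|D_Zw\| .
\end{equation}
Indeed, we may take $\e=1$. If $\|w_l\|=1$ and $\|D_Zw_l\|\to0$, then a subsequence converges weakly, and strongly on compact sets, to an $L^2$ harmonic form. Since $\Pi$ has finite rank, $\Pi w_l$ converges to the same form. So~\eqref{eq:fibre} follows by contradiction.

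Cut off $a$ at $\rho\sim\e^{3/4}$. By~\eqref{eq:concentrate}, this changes $a$ by $o(1)$. Multiply the result by functions on $S\cup T$ whose squares sum to $1$, supported in discs of radius $\e^{3/4}$ with bounded overlap and with gradients at most $C\e^{-3/4}$. By property (i), we obtain forms $w_l$ on $\R^2\times Z_\e$. The equations for $a$ and~\eqref{eq:grad} give $\sum\e^2\|Dw_l\|^2\to0$ for the product metric. By the identity in~\eqref{eq:product}, the same holds for $D_Z$.

Apply~\eqref{eq:fibre} on each fibre, and use~\eqref{eq:concentrate}. It follows that $a$ is within $o(1)$ of a fibrewise $L^2$ harmonic form. Over $T$ this form vanishes by Proposition~\ref{prop:L2}, since $a$ is invariant under the half-turn. So $a$ is within $o(1)$ of the product of $\kappa$ with a function on $S$.

\emph{Step 4: the limit on $S$.} Let $\zeta_0$ be a fixed cutoff in the tube around $S$. The norm $\|\kappa\|_{L^2(Z_\e)}$ is a constant multiple of $\e$. On $M_\e$ define
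$$\hat\kappa=\zeta_0\,\big(d(h^{-1}\vartheta)-\pi^*\varpi\big)\big/\|\kappa\|_{L^2(Z_\e)} .$$
By~\eqref{eq:curv}, this differs from the normalized fibrewise form $\kappa$ by at most $C/\rho$, and $|d\hat\kappa|\le C$. Both of these errors have $L^2$ norm at most $C\e^{1/2}$.

Let $u=\pi_*(a\w\hat\kappa)$ be the fibre integral, which is a $K$-invariant function on $S$. By Step 3, $\|u\|_{L^2(S)}\to1$. Also $du=\pi_*(da\w\hat\kappa)+o(1)$ is bounded in $L^2(S)$. So a subsequence converges, weakly in $W^{1,2}$ and strongly in $L^2$, to some $u_\infty\ne0$.

Let $v$ be a smooth function on $S$. The mass of $\hat\kappa$ concentrates in $\{\rho\le R\}$, and $\kappa$ is anti-self-dual. Therefore, with the same sign in both formulas,
$$\ip a{v\hat\kappa}=\pm\ip uv_S+o(1),\qquad\ip{da}{d(v\hat\kappa)}=\pm\ip{du}{dv}_S+o(1).$$
Hence $\Delta_Su_\infty=12u_\infty$, which contradicts Lemma~\ref{lem:surfaces}.
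\end{proof}

%%%%%%%%%%%%
\section{Nearly K\"ahler structures on the six-sphere} \label{sec:sphere}
%%%%%%%%%%%%

It remains to identify the manifold $M=M_\e$. Let $W\subset M$ be the union of the core spheres of the Atiyah--Hitchin fibres. It is an $S^2$-bundle over $T$, and has codimension $2$. Choose loops $\ell_1,\ell_2$ in $W$ that lift the circles
$$C_1=\{(\qj,e^{\qi t})\},\qquad C_2=\{(q,1):q\perp\qi\}.$$

\begin{lemma} \label{lem:monodromy}
The normal bundle of $W$ is non-orientable along $\ell_1$.
\end{lemma}
\begin{proof}
Let $m\in\Z_2$ be the monodromy along $C_1$ of the $\Z_2$ factor of the principal $H_{-2}$-bundle. The half-turn acts freely on the core sphere, so it reverses its orientation. Since $M$ and $T$ are orientable, it suffices to show that $m=1$.

Trivialize the normal bundle of $T$ by the $\qi$-direction in $S^2$ and the $\qj$- and $\qk$-directions in $S^3$. Over the normal sphere bundle $C_1\times S^2$, the bundle $P$ is then the mapping torus of the $m$-th power of the half-turn, with $\hat\sigma$ the standard involution.

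Let $Y=\{p\in S^3:p\perp\qj\}$. The circle $C_1$ divides $\{\qj\}\times Y$ into two hemispheres, which $\sigma$ exchanges. Let $Y_+$ be one of them with a collar removed. Join $\partial Y_+$ to $\sigma(\partial Y_+)$ by the product of $C_1$ with the half great circle through the $\qi$-direction. This gives a sphere $Y'\subset X\setminus\Sigma$, and we compute the degree of $P$ on it in two ways.

Choose a section over $Y_+$, and use its image under $\hat\sigma$ over $\sigma Y_+$. Along $\partial Y_+$ the section turns through an angle $\pi l$ with $l\equiv m\bmod2$. Its image turns through $-\pi l$. So the degree is $\pm l$.

On the other hand, $Y'$ is homotopic in $X\setminus\Sigma$ to $\{q'\}\times Y$, where $q'$ is close to $\qj$ and not orthogonal to $\qi$. This sphere bounds a hemisphere of $\{q'\}\times S^3$ that misses $T$ and $S'$, and meets $S$ once, transversally. So the degree is $\pm1$, and $m=1$.
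\end{proof}

\begin{prop} \label{prop:topology}
The manifold $M$ is diffeomorphic to $S^6$.
\end{prop}
\begin{proof}
Let $Q=P\cup S\cup S'$ be obtained by filling in the two Taub--NUT ends of $P$. It has a circle action with orbit space $X\setminus T$, and $M\setminus W\cong Q/\hat\sigma$ with $\hat\sigma$ acting freely. The group $\pi_1(P)$ is generated by the fibre, which is contractible in $Q$. So $Q$ is simply connected and $\pi_1(M\setminus W)=\Z_2$. A meridian of $W$ generates the fundamental group of the Atiyah--Hitchin end, whose double cover is connected. Hence it is nontrivial in $\pi_1(M\setminus W)$, and $M$ is simply connected.

Let $\Bbbk$ be a field. The spheres $S,S'$ have codimension $4$ in $Q$, so the Gysin sequence gives
$$H^2(Q;\Bbbk)=H^2(P;\Bbbk)=H^2(X\setminus\Sigma;\Bbbk)/\langle c_1(P)\rangle .$$
In~\eqref{eq:H2}, the class $c_1(P)$ has $n_S=\pm1$, and $H^2(X\setminus T;\Bbbk)$ is the subspace $n_S=0$. Therefore
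\begin{equation} \label{eq:Q}
H^2(X\setminus T;\Bbbk)\cong H^2(Q;\Bbbk).
\end{equation}
This space is an extension of $\Bbbk$ by $H^2(X;\Bbbk)=\Bbbk$, and $\sigma$ acts by $-1$ on both pieces.

Suppose that $\operatorname{char}\Bbbk\ne2$. Then $H^2(M\setminus W;\Bbbk)=H^2(Q;\Bbbk)^\sigma=0$. By Lemma~\ref{lem:monodromy} and the Thom isomorphism, $H^2(M,M\setminus W;\Bbbk)=0$ as well. So $H^2(M;\Bbbk)=0$.

Now take $\Bbbk=\Z_2$. A free involution of a simply connected space $Y$ gives a natural exact sequence
$$0\to H^2(B\Z_2)\to H^2(Y/\Z_2)\to H^2(Y)^{\Z_2}\to H^3(B\Z_2).$$
By~\eqref{eq:Q} and the five lemma, $H^2(M\setminus W)\cong H^2((X\setminus T)/\sigma)$. A class pulled back from $(X\setminus T)/\sigma$ vanishes on the sphere linking $T$, because this sphere double covers an $\mathbb{RP}^2$. Hence $\dim H^2(M\setminus W)\le2$. Consider the exact sequence
$$H^1(M\setminus W)\to H^0(W)\to H^2(M)\to H^2(M\setminus W)\xrightarrow{\ \mathrm{res}\ }H^1(W),$$
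where $\mathrm{res}(c)(\ell)$ is the value of $c$ on the normal circle bundle over the loop $\ell$. The first map is onto, because the generator $w\in H^1(M\setminus W)$ is nonzero on a meridian. We claim that $\mathrm{res}$ has rank $2$.

The circle bundle over $\ell_1$ is a Klein bottle, and $w$ is nonzero on its fibre. So $\mathrm{res}(w^2)(\ell_1)=1$. Let $y$ be the class dual to $\{q=\qk\}/\sigma$ in $(X\setminus T)/\sigma$. This submanifold stays away from $C_1$, so $\mathrm{res}(y)(\ell_1)=0$. Among the linking $\mathbb{RP}^2$'s along $C_2$, it meets only the one at $(\qk,1)$, and it does so in a projective line. A meridian of $W$ projects to a noncontractible loop in this $\mathbb{RP}^2$, so $\mathrm{res}(y)(\ell_2)=1$. This proves the claim. Thus $\mathrm{res}$ is injective and $H^2(M;\Z_2)=0$.

It follows that $H_2(M;\Z)=0$. The complement of $S\cup W$ is double covered by a circle bundle, so the Euler characteristic of $M$ is that of $S\sqcup W$, namely $2$. By Poincar\'e duality, $M$ is a homotopy sphere. Every homotopy $6$-sphere is diffeomorphic to $S^6$ \cite{Smale,KM}.
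\end{proof}

\begin{thm} \label{thm:main}
For every sufficiently large integer $N$ there is a strict nearly K\"ahler structure $(g_N,J_N)$ on $S^6$ with $\Ric(g_N)=5g_N$, such that
$$\lim_{N\to\infty}2N\,\Vol(S^6,g_N)=\Vol(M_0),$$
and $(S^6,g_N)$ converges to the orbifold $X/\sigma$ in the Gromov--Hausdorff sense. In particular, $S^6$ admits infinitely many pairwise non-homothetic nearly K\"ahler structures.
\end{thm}
\begin{proof}
The hypotheses of Theorem~\ref{thm:perturb} hold by Lemma~\ref{lem:geometry}, Proposition~\ref{prop:error}, Lemma~\ref{lem:H3}, and Proposition~\ref{prop:H4}. So $C(M_\e)$ has a torsion-free $\G$ structure of weight $3$. By Lemma~\ref{lem:cone} and Proposition~\ref{prop:topology}, it is the cone over a nearly K\"ahler structure on $S^6$.

The identity map between this cone and the Riemannian cone over $M_\e$ is $(1+o(1))$-bi-Lipschitz. The volume of a link is $7$ times the volume of the unit ball of its cone, so the volume formula follows from Lemma~\ref{lem:geometry}. The Gromov--Hausdorff distance between the two links also tends to zero, and $M_\e$ converges to $X/\sigma$ by construction. Finally, the scalar curvature is fixed and the volumes take infinitely many values.
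\end{proof}

\begin{cor}
There are infinitely many pairwise non-isometric cones with holonomy exactly $\G$ whose links are diffeomorphic to $S^6$. Their volume densities are not bounded away from zero.
\end{cor}
\begin{proof}
The cone over a simply connected nearly K\"ahler $6$-manifold other than the round sphere has holonomy $\G$ \cite{Bar}. Its density is proportional to the volume of the link.
\end{proof}

%%%%%%%%%%%%
\section{Summary and discussion} \label{sec:conclusion}
%%%%%%%%%%%%

We have shown that $S^6$ has infinitely many nearly K\"ahler structures, and in particular that it has a collapsing sequence of Einstein metrics with fixed positive scalar curvature. The proof of Proposition~\ref{prop:H4} is by contradiction, so we do not obtain an explicit value of $N$ beyond which the construction works.

The two kinds of bubbles play different roles. The Taub--NUT fibres supply the Euler characteristic, and they bring the operator $\Delta_S-12$ into the analysis. Its kernel comes from translating $S$ along the factor $S^3$ of $X$, and the group $K$ serves to remove it. The Atiyah--Hitchin fibres allow us to divide by $\sigma$, which removes the second cohomology. They contribute nothing to the spectrum, because the half-turn removes their harmonic form.

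The construction suggests the following questions.
\begin{itemize}
\item Do $\mathbb{CP}^3$ and the flag manifold $\SU3/T^2$ admit inhomogeneous nearly K\"ahler structures? Other circle actions on $M_0$ and other surfaces $\Sigma$ may be relevant here.
\item Is the number of nearly K\"ahler structures on $S^6$ with scalar curvature $30$ and volume at least $v$ finite, up to isomorphism, for each $v>0$?
\item Are the cones over $(S^6,g_N)$ the tangent cones at infinity of complete smooth manifolds with holonomy $\G$?
\end{itemize}

\end{document}
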